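\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\integer}{\mathbb{Z}}
\newcommand{\rational}{\mathbb{Q}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\complex}{\mathbb{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\energy}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{rems}[equation]{Remarks}
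\newtheorem{notation}[equation]{Notation}

\begin{document}

\title[Volume-preserving actions of $\Aut(F_n)$]{Volume-preserving actions of automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Zimmer's conjecture for $\Aut(F_n)$, up to an additive constant in the dimension. There is an absolute constant~$C$, such that every $C^\infty$, volume-preserving action of $\Aut(F_n)$ on a closed, connected manifold of dimension less than $n-C$ has finite image. More generally, in these dimensions, a $C^\infty$ action of a finite-index subgroup preserves a Riemannian metric as soon as it preserves a probability measure. Also, every complex representation of such a subgroup in dimension less than $n-C$ has bounded image.
\end{abstract}

\maketitle

\section{Introduction}

Zimmer conjectured that, for $n \ge 3$, every $C^\infty$, volume-preserving action of $\SL(n,\integer)$ on a closed manifold of dimension less than~$n$ is \emph{finite}, that is, has finite image. This is now a theorem of Brown, Fisher, and Hurtado \cite{BFH}. The corresponding problem for the automorphism group of the free group~$F_n$, which also acts on the $n$-torus, has remained open. (See \cite{BV-problems,BV-spheres,Ye-survey} for the comparison of $\Aut(F_n)$ with lattices, and for its actions on manifolds.) In this paper, we solve it up to an additive constant in the dimension. The letter~$C$ denotes a single absolute constant, whose existence is part of each statement.

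\begin{thm} \label{AutNoAct}
Every $C^\infty$, volume-preserving action of $\Aut(F_n)$ on a closed, connected manifold of dimension less than $n-C$ is finite.
\end{thm}

\begin{rem}
Bridson and Vogtmann \cite{BV-spheres} proved a sharp theorem of this kind for $C^0$ actions on homology spheres and acyclic manifolds, and Ye \cite{Ye-Euler} treated orientable manifolds whose Euler characteristic is not divisible by~$6$. These proofs use finite subgroups, as does the study of low-dimensional linear representations in \cite{PotapchikRapinchuk}. They do not apply to arbitrary manifolds, or to torsion-free subgroups. For arbitrary manifolds, the best previous result that we know is in dimension~$2$, where it follows from property~$(T)$ \cite{KKN} and a recent theorem of Lee and Miller \cite[Thm.~1.5]{LeeMiller}.
\end{rem}

Theorem~\ref{AutNoAct} will be deduced from a result that needs neither torsion nor a smooth invariant measure:

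\begin{thm} \label{Isometric}
Assume:
\begin{enumerate} \renewcommand{\theenumi}{\alph{enumi}}
\item $\Gamma$ is a subgroup of finite index in $\Aut(F_n)$ or $\Out(F_n)$,
\item $M$ is a closed, connected manifold, with $\dim M < n-C$, and
\item $\Gamma$ acts on~$M$ by $C^\infty$ diffeomorphisms that preserve a Borel probability measure.
\end{enumerate}
Then $\Gamma$ preserves a $C^\infty$ Riemannian metric on~$M$.
\end{thm}

Most of our work goes into the following substitute for cocycle superrigidity.

\begin{thm} \label{Cocycle}
Assume:
\begin{enumerate} \renewcommand{\theenumi}{\alph{enumi}}
\item $\Gamma$ is a subgroup of finite index in $\Aut(F_n)$, with a measure-preserving action on a standard probability space $(X,\mu)$,
\item $\alpha \colon \Gamma \times X \to \GL(d,\complex)$ is a measurable cocycle, such that $\alpha(\gamma,\cdot)$ is essentially bounded for each $\gamma \in \Gamma$, and
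\item $d < n-C$.
\end{enumerate}
Then $\alpha$ is cohomologous to a cocycle with values in the unitary group.
\end{thm}

\begin{cor} \label{Homs}
Let $\Gamma$ have finite index in $\Aut(F_n)$ or $\Out(F_n)$, and let $d < n-C$. Then every homomorphism from~$\Gamma$ to $\GL(d,\complex)$ has bounded image, and every homomorphism from~$\Gamma$ to $\GL(d,\integer)$ or $\Out(F_d)$ has finite image.
\end{cor}

\begin{rems} \label{IntroRems} \
\begin{enumerate}
\item The action on the $n$-torus shows that only the constant can be improved. In fact, a finite-index subgroup of $\Aut(F_n)$ maps onto a finite-index subgroup of $\GL(n-1,\integer)$ \cite{GrunewaldLubotzky}, so $C \ge 1$. We expect that $C = 1$ works for $n \ge 4$, but we do not prove this, and our results say nothing about small~$n$. We also do not prove that the isometric action in Theorem~\ref{Isometric} is finite (see Remark~\ref{Buildings}).

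\item The strategy has a parallel in the work of Morris and Zimmer \cite{MorrisZimmer} on $\SL(n,\rational)$. They attach a Kazhdan subgroup to each finite set~$S$ of primes, pass to a compact model for its action, and then compare the models as $S$ varies. We let $S$ be a set of basis elements of~$F_n$, and use the Kazhdan subgroups $\Aut(F_S)$. Our compact models are compact reductions of a cocycle. The comparison, which in \cite{MorrisZimmer} is made by the Congruence Subgroup Property, is made here by a spectral estimate (Theorem~\ref{Angle}). It shows that a compact model for one set~$S$ of bounded size, defined over more than half of an ergodic space, forces a compact model for the whole group (Theorem~\ref{Small}).
\end{enumerate}
\end{rems}

\section{Proof of Theorems \ref{AutNoAct} and \ref{Isometric} and Corollary \ref{Homs}}

Assume Theorem~\ref{Cocycle} for now. We may suppose $C \ge 300$. Let $\rho_{ij}$ and $\lambda_{ij}$ be the Nielsen automorphisms $x_i \mapsto x_ix_j$ and $x_i \mapsto x_jx_i$, where $x_1,\ldots,x_n$ is a basis of~$F_n$. They generate a subgroup $\SAut(F_n)$ of index two. We will need property~$(T)$ in the following quantitative form.

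\begin{thm}[Kaluba--Kielak--Nowak \cite{KKN}] \label{KKN}
There is a constant $\kappa > 0$ with the following property. If $n \ge 6$, and $v$ is a vector in a unitary representation of $\SAut(F_n)$ that has no nonzero invariant vectors, then $\|sv-v\| \ge \kappa\, n^{-1/2}\|v\|$ for some Nielsen automorphism~$s$.
\end{thm}

The passage from a measurable metric to a smooth one is provided by the next theorem. It is not used in the proof of Theorem~\ref{Cocycle} or Corollary~\ref{Homs}.

\begin{thm}[Lee--Miller {\cite[Thm.~1.4]{LeeMiller}}] \label{LM}
Suppose a discrete group with property~$(T)$ acts by $C^\infty$ diffeomorphisms on a closed, connected manifold of dimension at least~$2$, and preserves a Borel probability measure~$\mu$. If it preserves a measurable Riemannian metric {\upshape(}defined $\mu$-a.e.{\upshape)}, then it preserves a $C^\infty$ Riemannian metric.
\end{thm}

\begin{proof}[Proof of Theorem \ref{Isometric}]
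By taking an inverse image, we may assume $\Gamma \subseteq \Aut(F_n)$. Apply Theorem~\ref{Cocycle} to the complexified derivative cocycle. The real part of the resulting Hermitian metric is a measurable invariant Riemannian metric, so Theorem~\ref{LM} applies. (If $\dim M = 1$, apply it to $M \times S^1$.)
\end{proof}

\begin{proof}[Proof of Theorem \ref{AutNoAct}]
Let $d \ge 1$ be the dimension. By Theorem~\ref{Isometric}, the closure~$K$ of the image of $\SAut(F_n)$ is a compact Lie group. It acts faithfully, so its rank is at most~$d$.

Any homomorphism from $\SAut(F_n)$ that kills the alternating group $\Alt(n)$ is trivial. Indeed, all $\rho_{ij}$ then have the same image, and $\rho_{23}\rho_{12}\rho_{23}^{-1} = \rho_{12}\rho_{13}$; the same argument applies to the~$\lambda_{ij}$.

Suppose the Lie algebra of~$K$ has a simple ideal~$\mathfrak s$. There are fewer than~$n$ such ideals, and $|\Out(\mathfrak s)| \le 6$, so $\SAut(F_n)$ preserves~$\mathfrak s$ and acts on it by inner automorphisms. The group of inner automorphisms embeds in $\PGL(N,\complex)$, with $N \le \max\{d+1,248\}$. (In rank at most~$8$, use the adjoint representation. In higher rank, use the standard representation: nontrivial orbits of $\mathrm{SU}(k)$, $\mathrm{Spin}(k)$, and $\mathrm{Sp}(k)$ have dimension at least $2k-2$, $k-1$, and $4k-4$, respectively.) But $\Alt(n)$ has no nontrivial projective representation of dimension less than $n-2$ \cite[Prop.~5.3.7]{KleidmanLiebeck}. So $K$ centralizes~$\mathfrak s$, which is absurd.

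Therefore $K$ is virtually abelian, and property~$(T)$ implies that the action is finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Homs}]
For the linear groups, let $X$ be a point in Theorem~\ref{Cocycle}. It follows that a homomorphism to $\Out(F_d)$ maps a finite-index subgroup of~$\Gamma$ into the kernel of $\Out(F_d) \to \GL(d,\integer)$. This kernel is residually torsion-free nilpotent \cite{BassLubotzky}, so it has no nontrivial Kazhdan subgroups. (This last step is taken from \cite{BridsonWade}.)
\end{proof}

\section{Proof of Theorem \ref{Cocycle}}

By inducing the action and the cocycle, we may assume $\Gamma = \Aut(F_n)$. Sets of measure zero will be ignored.

\begin{notation} \
\begin{enumerate}
\item $[k] = \{1,\ldots,k\}$. For $S \subseteq [n]$, let $F_S = \langle x_i : i \in S\rangle$, and let $G_S$ be the copy of $\Aut(F_S)$ that fixes the other basis elements. We write $G_k$ for $G_{[k]}$.
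\item For $i \notin S$ and $u \in F_S$, the automorphism $r_i(u)$ sends $x_i$ to $x_iu$, and fixes the other basis elements. Let $R_i^S = r_i(F_S)$. For fixed~$S$, these groups commute with each other, and $R_i^S\,G_S \cong F_S \rtimes \Aut(F_S)$.
\item In a unitary representation, $P_K$ is the orthogonal projection on the $K$-invariant vectors. We write $P_S$ for $P_{G_S}$.
\item A \emph{$K$-bundle} is a measurable Hermitian vector bundle~$V$ of finite rank over a standard probability space $(X,\mu)$, on which $K$ acts by bundle automorphisms that preserve~$\mu$ and have essentially bounded norm. Invariant subbundles, quotients, and duals of $K$-bundles are $K$-bundles. The bundle is \emph{ergodic} if $X$ is, and is \emph{compact} if it has a measurable $K$-invariant Hermitian metric.
\item If $V$ is a $G_n$-bundle and $K \subseteq G_n$, then $E_K$ is the complement of the largest $K$-invariant subset of~$X$ over which $V$ is a compact $K$-bundle. It increases with~$K$, and $E_{gKg^{-1}} = gE_K$.
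\item For $n \ge 2$, $d(n)$ is the smallest rank of a noncompact $G_n$-bundle. The action on~$\complex^n$ shows $d(n) \le n$. We wish to show $d(n) \ge n-C$.
\end{enumerate}
\end{notation}

Let $V$ be a $G_n$-bundle. We first recall two standard invariants of its restriction to a subgroup.

The algebraic hulls \cite[\S9.2]{ZimmerBook} over the ergodic components of a subgroup~$K$ form a measurable field of real algebraic groups $\HH_K(x) \subseteq \GL(V_x)$. This field increases with~$K$, and is invariant under the normalizer of~$K$. The group $\HH_K(x)$ is compact if and only if $x \notin E_K$. Over an ergodic component, the $K$-invariant subbundles of~$V$, and the $K$-invariant real subbundles of $\End V$, correspond to the subspaces that are invariant under $\HH_K(x)$.

Now let $\varphi \colon L \to G_n$ be a homomorphism, where $L$ carries a finitely supported, symmetric probability measure whose support generates. A two-sided sequence~$\omega$ of independent steps defines a random walk $(w_k)_{k \in \integer}$ on~$L$. By the Oseledets Theorem, $V_x$ is the direct sum of subspaces on which
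$$ \lim_{k \to \pm\infty} \frac1k \log \|\varphi(w_k)v\| = \lambda \qquad (v \ne 0), $$
for various real numbers~$\lambda$. Let $h_\varphi(\omega,x) \in \End V_x$ be multiplication by~$\lambda$ on each of these subspaces. We write $h_K$ when $\varphi$ is the inclusion of~$K$. The group $G_n$ acts on sections of $\End V$, and $g \cdot h_\varphi = h_{g\varphi g^{-1}}$.

\begin{lem} \label{Lyap} \
\begin{enumerate}
\item \label{Lyap-trace} The eigenvalues of $h_\varphi(\omega,x)$ depend only on~$x$. Every $\varphi(L)$-invariant subbundle is preserved by~$h_\varphi$, and $h_\varphi$ has trace~$0$ on it.
\item \label{Lyap-T} $h_K = 0$ outside~$E_K$, and $\HH_K(x)$ is amenable wherever $h_K = 0$. If $K$ has property~$(T)$, then $h_K \ne 0$ on~$E_K$.
\item \label{Lyap-normal} If $\varphi(L)$ normalizes a subgroup~$R$, and $g \in R$, then $g \cdot h_\varphi = h_\varphi$ outside~$E_R$.
\item \label{Lyap-commute} If the images of $\varphi$ and~$\psi$ commute, then $h_\varphi(\omega,x)$ commutes with $h_\psi(\omega',x)$, and their product has trace~$0$, for a.e.\ $(\omega,\omega',x)$.
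\end{enumerate}
\end{lem}

\begin{proof}
(\ref{Lyap-trace}) The first assertion follows from the random ergodic theorem. For the second, apply the Oseledets Theorem to the subbundle. The trace is the average of the logarithmic Jacobian of one step over an ergodic component. This vanishes because the walk is symmetric and $\mu$ is invariant.

(\ref{Lyap-T}) An invariant metric makes the exponents vanish, by recurrence. Conversely, if they vanish, then any stationary lift of~$\mu$ to the bundle of complete flags is invariant \cite{Ledrappier}. Over each ergodic component, the cocycle then reduces to the stabilizer of a probability measure on the flag variety, which is an amenable algebraic group \cite[\S3.2]{ZimmerBook}. If $K$ has property~$(T)$, it reduces further to a compact group \cite[Thm.~9.1.1]{ZimmerBook}.

(\ref{Lyap-normal}) Choose an $R$-invariant metric outside~$E_R$, and let $D(x)$ be its bi-Lipschitz constant with respect to the given norm. The vectors $\varphi(w_k)v$ and $\varphi(w_k)gv$ differ by an element of~$R$. Hence, their norms differ by a factor of at most $D\bigl(\varphi(w_k)x\bigr)\,D\bigl(\varphi(w_k)gx\bigr)$. This factor is bounded in probability, so $v$ and $gv$ have the same exponents, in both directions of time.

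(\ref{Lyap-commute}) For fixed~$\omega$, the eigenspaces of $h_\varphi(\omega,\cdot)$ are subbundles that are invariant under the image of~$\psi$. Apply~(\ref{Lyap-trace}) to them.
\end{proof}

The next two theorems compare the groups~$G_S$ for different~$S$. They are proved in Sections \ref{AngleSect} and~\ref{SmallSect}.

\begin{thm} \label{Angle}
There is an absolute constant $\theta \in (0,1)$, such that if $A$, $T$, and~$B$ are disjoint, with $|T| \ge 6$, then
$$ \| P_{A \cup T}\,P_{T \cup B} - P_{A \cup T \cup B}\| \le \theta^{|T|-3} $$
in every unitary representation of $G_{A \cup T \cup B}$.
\end{thm}

\begin{thm} \label{Small}
There is an absolute constant $m \ge 6$, such that if $n \ge m$, and $V$ is any ergodic, noncompact $G_n$-bundle, then $\mu(E_{G_m}) \ge 1/2$, and
$$ \mu(E_{G_k}) \ge 1 - 2\,\theta^{2(k-m-3)} \qquad \text{for } m+6 \le k \le n. $$
\end{thm}

We also need to understand the groups~$R_i^S$. The conjugacy in the following proof is the one that Formanek and Procesi \cite{FormanekProcesi} used to show that $\Aut(F_n)$ is not linear.

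\begin{lem} \label{Row}
Let $R = R_i^S$ and $\Lambda = R\,G_S$, where $6 \le |S| \le n-2$. Then $\HH_R(x)$ has bounded image on each irreducible subquotient of the $\HH_\Lambda(x)$-module~$V_x$.
\end{lem}

\begin{proof}
We first show $h_R = 0$. Choose $j \notin S \cup \{i\}$, and consider the commuting homomorphisms $\varphi = r_i$ and $\psi = r_j$ of~$F_S$. The two conclusions of Lemma~\ref{Lyap}(\ref{Lyap-commute}) are bilinear, so they hold on the linear spans of the essential ranges of $h_\varphi(\cdot,x)$ and $h_\psi(\cdot,x)$. Therefore they hold a.e.\ with $\omega' = \omega$.

Let $v$ be a joint eigenvector, with eigenvalues $\lambda$ and~$\lambda'$. Then $\psi(w_k)v$ is in the $\lambda$-eigenspace of $h_\varphi\bigl(\omega,\psi(w_k)x\bigr)$, and the pair $\bigl(\omega,\psi(w_k)x\bigr)$ has the same distribution as $(\omega,x)$. Hence $k^{-1}\log\|\varphi(w_k)\psi(w_k)v\|$ tends to $\lambda+\lambda'$ in probability, as $k \to \pm\infty$. This means $h_{\varphi\psi} = h_\varphi + h_\psi$, so
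$$ \int \tr h_{\varphi\psi}^2 = \int \tr h_\varphi^2 + \int \tr h_\psi^2 .$$
On the other hand, $\varphi(u)\psi(u)$ fixes $x_ix_j^{-1}$, so the automorphism $x_i \mapsto x_ix_j^{-1}$ conjugates $\psi$ to~$\varphi\psi$. Thus, the first and last integrals are equal, and we conclude that $h_\varphi = 0$.

Hence $\HH_R(x)$ is amenable. Its Lie algebra defines a $\Lambda$-invariant real subbundle of $\End V$, so $\HH_R(x)^\circ$ is normal in $\HH_\Lambda(x)$. Let $\mathbf L$ be the quotient of $\HH_\Lambda(x)$ by its unipotent radical. Since $\Lambda$ has property~$(T)$ (see Lemma~\ref{Trace} below), the amenable quotient $\mathbf L/[\mathbf L^\circ,\mathbf L^\circ]$ is compact, by \cite[Thm.~9.1.1]{ZimmerBook} and the minimality of the hull. Therefore, every connected, amenable, normal subgroup of~$\mathbf L$ is bounded. The unipotent radical is trivial on irreducible subquotients, so the lemma follows.
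\end{proof}

We claim there is an absolute constant~$C$, such that
\begin{equation} \label{Recursion}
d(n) \ge \min\bigl\{\, d(n-1)+1,\ d(n-2)+2 \,\bigr\} \qquad \text{for all } n > C.
\end{equation}
This implies $d(n) \ge n-C$, by induction. Suppose \eqref{Recursion} fails for some large~$n$, and let $V$ be an ergodic, noncompact $G_n$-bundle of rank $d = d(n)$. Then
$$ d \le n, \qquad d \le d(n-1), \qquad d \le d(n-2)+1 .$$
Let $R = R_n^{[m]}$. We will estimate $\mu(E_R)$ in two incompatible ways.

For $j \in \{n-3,n-2,n-1\}$, put $S_j = [n-1] \smallsetminus \{j\}$. Let $U_j(x)$ be the space of vectors in~$V_x$ whose orbit under $\HH_{R_n^{S_j}}(x)$ is bounded, and define $U_j^*(x) \subseteq V_x^*$ in the same way. These subbundles are $G_{S_j}$-invariant. Over an ergodic component of $R_n^{S_j}G_{S_j}$, choose a composition series of~$V$. If the component meets $E_{G_{S_j}}$, then $G_{S_j}$ has a nonzero exponent on one of the composition factors, so this factor has rank at least $d(n-2) \ge d-1$. It is therefore either a subbundle or a quotient of~$V$. By Lemma~\ref{Row}, we conclude that
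\begin{equation} \label{Codim}
\text{either $U_j(x)$ or $U_j^*(x)$ has codimension at most $1$, for $x \in E_{G_{S_j}}$.}
\end{equation}

Next, we show that, for $j \ne l$,
\begin{equation} \label{Coincide}
\mu\bigl\{\, x \in E_{G_{n-1}} : U_j(x) = U_l(x), \text{ and this is a hyperplane} \,\bigr\} \le \theta^{n-6}.
\end{equation}
We use a familiar device from the rigidity theory of cocycles (cf.\ \cite{Furman}). Consider the graphs of $U_j$ and~$U_l$, over the parts of $E_{G_{n-1}}$ where they are hyperplanes. Let $Z$ be the union of their translates under $G_{n-1}$. It has an invariant measure, obtained by integrating the counting measures on the fibers against~$\mu$.

If $L^2(Z)$ had a nonzero invariant vector, then $Z$ would have an absolutely continuous invariant probability measure. The pullback of~$V$ to~$Z$ has a nonzero exponent, and its quotient by the tautological hyperplane has exponent~$0$, by Lemma~\ref{Lyap}. So the tautological hyperplane would be a noncompact $G_{n-1}$-bundle of rank $d-1 < d(n-1)$. Hence there is no such vector. The indicator functions of the two graphs have norm at most~$1$, and are invariant under $G_{S_j}$ and~$G_{S_l}$, respectively. Since $|S_j \cap S_l| = n-3$, Theorem~\ref{Angle} bounds their inner product by $\theta^{n-6}$. This is~\eqref{Coincide}. The same argument applies to~$V^*$.

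Suppose $x$ is in all three sets $E_{G_{S_j}}$, and is in none of the six exceptional sets that we have just estimated. By~\eqref{Codim} and the pigeonhole principle, there exist $j \ne l$, such that $U_j(x) + U_l(x) = V_x$ or $U_j^*(x) + U_l^*(x) = V_x^*$. Since $R$ is contained in each $R_n^{S_j}$, this implies that $\HH_R(x)$ is compact. Hence, Theorem~\ref{Small} yields
\begin{equation} \label{RowSmall}
\mu(E_R) \le 6\,\theta^{2(n-m-5)} + 6\,\theta^{n-6}.
\end{equation}

For the second estimate, let $q = \lfloor n/(2m) \rfloor$. Give $2qm$ of the basis elements the names $a_{i,s}$ and~$b_{j,s}$, where $i,j \in [q]$ and $s \in [m]$. For each pair $(i,j)$, let $\Aut(F_m)$ act on the free factor that has the basis $y_s = a_{i,s}b_{j,s}$. We extend this action to~$F_n$ in two ways:
\begin{itemize}
\item $\varphi_{ij}$ fixes all of the original basis elements other than $a_{i,1},\ldots,a_{i,m}$, and
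\item $\psi_{ij}$ fixes all of the original basis elements other than $b_{j,1},\ldots,b_{j,m}$.
\end{itemize}
Both are conjugate to the inclusion of~$G_m$. The images of $\varphi_{ij}$ and $\varphi_{i'j'}$ commute if $i \ne i'$, because they act on disjoint parts of a common basis. Likewise, the images of $\psi_{ij}$ and $\psi_{i'j'}$ commute if $j \ne j'$.

Work in the basis where each $a_{i,s}$ has been replaced by~$y_s$, and let $g_s$ be the automorphism $b_{j,s} \mapsto b_{j,s}y_s^{-1} = a_{i,s}^{-1}$. Then $g_1 \cdots g_m$ conjugates $\varphi_{ij}$ to~$\psi_{ij}$. Each $g_s$ belongs to a conjugate of~$R$ that is normalized by the image of~$\varphi_{ij}$. From Lemma~\ref{Lyap}(\ref{Lyap-normal}), Lemma~\ref{Lyap}(\ref{Lyap-T}), and Theorem~\ref{Small}, we see that the event
\begin{equation} \label{Good}
h_{\varphi_{ij}}(\omega_{ij},x) = h_{\psi_{ij}}(\omega_{ij},x) \ne 0
\end{equation}
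has probability at least $\frac12 - m\,\mu(E_R)$.

Choose the sequences $\omega_{ij}$ independently. By Lemma~\ref{Lyap}(\ref{Lyap-commute}), the operators that satisfy~\eqref{Good} commute with each other, and are orthogonal for the trace form. Diagonalizing them simultaneously gives nonzero orthogonal vectors in~$\real^d$, so there are at most~$d$ of them. Therefore
$$ q^2\bigl(\tfrac12 - m\,\mu(E_R)\bigr) \le d \le n .$$
Since $m$ and~$\theta$ are absolute constants, this contradicts~\eqref{RowSmall} when $n$ is large. This establishes~\eqref{Recursion}, and completes the proof of Theorem~\ref{Cocycle}.

\section{Proof of Theorem \ref{Angle}} \label{AngleSect}

The theorem would be false for symmetric groups, so we need to use something besides the permutations of the basis. The following lemma plays the role that relative property~$(T)$ plays in estimates for $\SL(n,\integer)$ (cf.\ \cite{Kassabov}).

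\begin{lem} \label{Trace}
Let $F$ be a free group of finite rank at least~$2$, and let $y$ be a basis element. If $v$ is an $\Aut(F)$-invariant vector in a unitary representation of $F \rtimes \Aut(F)$, then $\|v - P_Fv\| \le 3\|yv-v\|$. In particular, if $\Aut(F)$ has property~$(T)$, then so does $F \rtimes \Aut(F)$.
\end{lem}

\begin{proof}
Every primitive element moves~$v$ by the same distance $\delta = \|yv-v\|$. If $F = A * \langle z\rangle$, then $uz$ is primitive for all $u \in A$. So every element of~$A$ moves~$v$ by at most~$2\delta$, which implies $\|v-P_Av\| \le 2\delta$. Choose two such factors $A$ and~$A'$ that generate~$F$.

Since $v$ is invariant under the inner automorphisms, $\tau(a) = \langle av,v\rangle$ is a trace on the von Neumann algebra generated by~$F$. A trace is subadditive on joins of projections, so
$$ \|v-P_Fv\|^2 = \tau\bigl((1-P_A) \vee (1-P_{A'})\bigr) \le \tau(1-P_A) + \tau(1-P_{A'}) \le 8\delta^2 .$$
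For the last assertion, approximate an almost-invariant vector by an $\Aut(F)$-invariant vector~$v$, and note that $P_Fv$ is invariant under the entire semidirect product.
\end{proof}

We will use the following observation when applying Theorem~\ref{KKN}. If a vector is fixed by some automorphism $x_i \mapsto x_i^{-1}$, then its projection on the $\SAut$-invariant vectors is $\Aut$-invariant.

\begin{lem} \label{Bessel}
Let $c_0 = 16/\kappa^2$ and $k \ge 6$. In a unitary representation of~$G_k$ with no nonzero invariant vectors, we have $\sum_{j=1}^k \|P_{[k] \smallsetminus \{j\}}v\|^2 \le c_0\|v\|^2$ for all~$v$.
\end{lem}

\begin{proof}
Let $v_j = P_{[k] \smallsetminus \{j\}}v$ and $z = \sum v_j$. Apply Theorem~\ref{KKN} to the vector $(\sigma z)_{\sigma \in \Sym(k)}$ in a direct sum of copies of the representation. We find that, for $s = \rho$ or $s = \lambda$, the average of $\|s_{ij}z - z\|^2$ over all $i \ne j$ is at least $\kappa^2\|z\|^2/k$. However, $s_{ij}$ fixes~$v_l$ for $l \ne i,j$, so $\|s_{ij}z-z\|^2 \le 8\|v_i\|^2 + 8\|v_j\|^2$. Therefore $\|z\|^2 \le c_0\sum\|v_j\|^2$. Combine this with $\sum\|v_j\|^2 = \langle z,v\rangle \le \|z\|\,\|v\|$.
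\end{proof}

\begin{prop} \label{Gap}
There is an absolute constant $c_1 \ge 1$ with the following property. Suppose $n \ge 6$ and $[n] = S \sqcup T$, with $|S|,|T| \ge 2$. If a vector~$v$ in a unitary representation of~$G_n$ is invariant under $G_S \times G_T$, and every Nielsen automorphism moves~$v$ by at most~$\delta$, then $\|v - P_{[n]}v\| \le c_1\delta$.
\end{prop}

\begin{proof}
For bounded~$n$, this follows from Theorem~\ref{KKN}. So we may assume $n \ge 4c_0+12$.

The projections on the invariant vectors of the groups $R_i^S$, for $i \in T$, commute with each other, with all of these groups, and with~$G_S$. Hence $v$ is an orthogonal sum of $G_S$-invariant vectors~$v_J$, for $J \subseteq T$, where $v_J$ is $R_i^S$-invariant for $i \notin J$, and is orthogonal to the $R_i^S$-invariant vectors for $i \in J$.

Fix a basis element $y = x_j$ with $j \in S$. For $I \subseteq T$, let $r_I = \prod_{i \in I} r_i(y)$. If $i_0 \in I$, then $r_I$ fixes $x_ix_{i_0}^{-1}$ for all $i \in I$, so $r_I$ is conjugate to $r_{i_0}(y)$ by an element of~$G_T$. Therefore $\|r_Iv-v\| \le \delta$ for all~$I$. On the other hand, if $i \in J$ and $i \notin I$, then Lemma~\ref{Trace} gives
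$$ \tfrac13\|v_J\| \le \|r_i(y)v_J - v_J\| \le \|r_{I \cup \{i\}}v_J - v_J\| + \|r_Iv_J - v_J\| .$$
So the average of $\|r_Iv_J - v_J\|^2$ over all~$I$ is at least $\|v_J\|^2/36$. Summing over $J \ne \emptyset$ yields $\|v - v_\emptyset\| \le 6\delta$. Hence, every element of $\prod_{i \in T} R_i^S$ moves~$v$ by at most~$12\delta$. The same is true for left multiplications, and with $S$ and~$T$ interchanged.

Perform the three moves
$$ (x,y) \to (xy,y) \to (xy,x^{-1}) \to (y,x^{-1}) $$
simultaneously on any collection of disjoint pairs of basis elements, where each pair has one index in~$T$ and one in~$S$. Up to an element of $G_S \times G_T$, every permutation of the basis is obtained in this way. So every permutation moves~$v$ by at most~$36\delta$. Thus, there is a $\Sym(n)$-invariant vector~$u$, with $\|u-v\| \le 36\delta$.

We finish with a recursion of the kind used for the Kac walk in \cite{CCL}. Let $e_k = \|u - P_{[k]}u\|^2$. Applying Lemma~\ref{Bessel} to $u - P_{[k]}u$ gives $k(e_k - e_{k-1}) \le c_0e_k$. Hence $e_k \le \exp(2c_0/k)\,e_{k-1}$ for $k > n/2$. We may assume $|S| \ge n/2$. Since $e_{|S|} \le \|u-v\|^2$, we conclude that $e_n \le \exp(2c_0)\,(36\delta)^2$, and the proposition follows.
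\end{proof}

We now prove Theorem~\ref{Angle}. We may assume $A = [a]$, $A \cup T = [b]$, and $A \cup T \cup B = [n]$, and that there are no nonzero $G_n$-invariant vectors. Let
$$ \Phi_k = P_{[k]}, \qquad \Psi_k = P_{[n] \smallsetminus [k]}, \qquad \Pi_k = \Phi_k\Psi_k = \Psi_k\Phi_k .$$

Suppose $2 \le k \le n-2$, and let $v$ be a unit vector in the range of~$\Pi_k$. Every Nielsen automorphism either fixes~$v$, or is conjugate into~$G_{k+1}$ by a permutation that fixes~$v$. So it moves~$v$ by at most $2\|v - \Pi_{k+1}v\|$. By Proposition~\ref{Gap}, this implies
$$ \|\Pi_{k+1}\Pi_k\| \le \theta, \qquad \text{where } \theta^2 = 1 - 1/(4c_1^2). $$
The projections $\Phi_k$ decrease with~$k$, and the projections $\Psi_k$ increase. Hence, for $k \ge a$,
$$ \Pi_{k+1}\,\Phi_k\Psi_a = \Psi_{k+1}\Phi_{k+1}\Psi_a = \Phi_{k+1}\Psi_{k+1}\Psi_a = \Phi_{k+1}\Psi_a .$$
Therefore
$$ P_{A \cup T}\,P_{T \cup B} = \Phi_b\Psi_a = (\Pi_b\Pi_{b-1})(\Pi_{b-1}\Pi_{b-2}) \cdots (\Pi_{a+1}\Pi_a) .$$
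All but at most three of these $|T|$ factors have norm at most~$\theta$. This completes the proof.

\section{Proof of Theorem \ref{Small}} \label{SmallSect}

The main step is to patch together compact models for three overlapping subgroups.

\begin{notation} \label{Triangle} \
\begin{enumerate}
\item $V$ is an ergodic $G_n$-bundle, and $[n] = T \sqcup A_1 \sqcup A_2 \sqcup A_3$, with $|T| = t \ge 6$.
\item $(i,j,l)$ always denotes an ordering of $\{1,2,3\}$.
\item $H_i = G_{T \cup A_i}$ and $K_l = G_{T \cup A_i \cup A_j}$. Thus $H_l \subseteq K_i \cap K_j$.
\item $\epsilon = \theta^{t-3}$ and $\eta = 1/10$.
\end{enumerate}
\end{notation}

By Theorem~\ref{Angle}, in unitary representations of $K_l$ and~$G_n$, respectively, we have
\begin{equation} \label{TwoAngles}
\|P_{H_i}P_{H_j} - P_{K_l}\| \le \epsilon, \qquad \|P_{K_i}P_{K_j} - P_{G_n}\| \le \epsilon .
\end{equation}

\begin{prop} \label{Patch}
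There are absolute constants $t$ and $p_* > 0$, such that if $\mu(E_{K_l}) \le p_*$ for $l = 1,2,3$, then $V$ is compact.
\end{prop}

When the three sets are empty, this is an instance of Garland's method, in the nonlinear form due to Wang \cite{Wang}. In general, we must first enlarge the exceptional sets, so that each remaining ergodic component sees very little of them. Similar bookkeeping appears in the study of high-dimensional expanders \cite{EvraKaufman}. Note that, on $L^2(X)$, the projections~$P_K$ are conditional expectations.

\begin{lem} \label{Prune}
There are absolute constants $t$ and $p > 0$, such that $\epsilon \le 1/10$, and the following holds. Given $H_i$-invariant sets~$D_i$ with $\mu(D_i) \le p$, there are $H_i$-invariant sets $W_i \supseteq D_i$, such that $\mu(W_i) \le 1/10$, and $P_{H_i}\one_{W_j} \le \eta$ outside~$W_i$, for all $i \ne j$.
\end{lem}

\begin{proof}
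Starting with $N_{ij}^0 = \emptyset$, define
$$ W_i^k = D_i \cup N_{ij}^k \cup N_{il}^k, \qquad N_{ij}^{k+1} = \bigl\{ P_{H_i}\one_{W_j^k} > \eta \bigr\} .$$
These sets increase with~$k$, and we let $W_i = \bigcup_k W_i^k$. It suffices to bound $w_k = \max_i \mu(W_i^k)$. Put
$$ u_l^k = P_{K_l}\bigl(\one_{D_i \cup N_{il}^k} + \one_{D_j \cup N_{jl}^k}\bigr), \qquad Z_l^k = \{u_l^k > \eta/4\}, \qquad \beta = 8\epsilon^2/\eta^2 .$$
Then $u_l^k$ and $Z_l^k$ also increase with~$k$. We take $t$ large, so $\beta \le 1$.

We claim that
\begin{equation} \label{Light}
P_{K_l}\one_{N_{ij}^k} \le \beta\,u_l^k \qquad \text{outside } Z_l^k.
\end{equation}
Assume this holds for~$k$, and let $W = W_j^k$. Outside $Z_l^{k+1}$, we then have $P_{K_l}\one_W \le 2u_l^{k+1} \le \eta/2$. Since the first inequality in~\eqref{TwoAngles} holds over every $K_l$-invariant set, we also have
$$ P_{K_l}\bigl|P_{H_i}\one_W - P_{K_l}\one_W\bigr|^2 \le \epsilon^2\,P_{K_l}\one_W .$$
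Now Chebyshev's inequality gives~\eqref{Light} for $k+1$.

Fix~$k$, and let $y = \max \mu(N_{ij}^k \smallsetminus Z_l^k)$ and $z = \max \mu(Z_l^k)$. Integrating~\eqref{Light} gives
$$ y \le 2\beta(p+y+z) .$$
Also, $u_l^k$ is bounded by the sum of $P_{K_l}(\one_{Z_i^k} + \one_{Z_j^k})$ and a nonnegative function whose integral is at most $2(p+y)$. By ergodicity and the second inequality in~\eqref{TwoAngles}, the first summand is within $2\epsilon\sqrt z$ of its mean in~$L^2$. If $z \le \eta/32$, this mean is at most $\eta/16$, so the inequalities of Markov and Chebyshev give
$$ z \le 16(p+y)/\eta + (32\epsilon/\eta)^2z .$$
Fix $t$ so large that $(32\epsilon/\eta)^2 \le 1/2$ and $2\beta(1+32/\eta) \le 1/2$. Then the last two displayed inequalities imply $y \le p$ and $z \le 64p/\eta$. Thus,
$$ z \le \eta/32 \quad \Longrightarrow \quad w_k \le p + 2(y+z) \le 131p/\eta .$$

Finally, we have $w_0 \le p$, and Markov's inequality gives $w_k \le p + 2w_{k-1}/\eta$ and $z \le 8w_k/\eta$. So, if $p$ is a sufficiently small absolute constant, induction on~$k$ shows that $z \le \eta/32$ at every stage, and that $w_k \le 1/10$.
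\end{proof}

\begin{proof}[Proof of Proposition \ref{Patch}]
Take $t$ and~$p$ from Lemma~\ref{Prune}, and let $p_* = p/3$. The Hermitian metrics on~$V_x$ form a symmetric space~$Y_x$ of nonpositive curvature, and $G_n$ acts on the bundle~$Y$ of these spaces by fiberwise isometries. Choose a $K_l$-invariant section~$f_l$ of~$Y$ over $X \smallsetminus E_{K_l}$. Let
$$ D_l = E_{K_i} \cup E_{K_j} \cup \{\dist(f_i,f_j) > r\}, $$
where $r$ is so large that $\mu(D_l) \le p$. Let $W_l$ be given by Lemma~\ref{Prune}, and put
$$ \energy_l = \int_{X \smallsetminus W_l} \dist(f_i,f_j)^2\,d\mu, \qquad \energy = \energy_1 + \energy_2 + \energy_3 .$$

Keep the sets~$W_l$ fixed, and let $(f_1,f_2,f_3)$ vary among the triples of invariant sections at finite $L^2$-distance from the original one. These form a complete metric space, on which $\energy$ is finite and continuous. Given $\delta > 0$, Ekeland's variational principle \cite{Ekeland} provides a triple~$f$, such that $\energy(f') \ge \energy(f) - \delta\dist(f,f')$ for every triple~$f'$.

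The $L^2$ vector fields along~$f_3$ form an orthogonal representation of~$K_3$. It contains
$$ a = \one_{X \smallsetminus W_2}\exp_{f_3}^{-1}(f_1) \qquad \text{and} \qquad b = \one_{X \smallsetminus W_1}\exp_{f_3}^{-1}(f_2), $$
which are invariant under $H_2$ and~$H_1$, respectively. Let $\xi = P_{K_3}(a+b)$. If we replace $f_3$ with $\exp_{f_3}(s\xi)$, then the derivative of~$\energy$ at $s = 0$ is $-2\|\xi\|^2$. Hence $\|\xi\| \le \delta/2$. Therefore, \eqref{TwoAngles} gives
$$ \langle a,b\rangle \le \langle P_{K_3}a, P_{K_3}b\rangle + \epsilon\|a\|\,\|b\| \le \frac{\delta^2}{16} + \frac\epsilon2(\energy_1 + \energy_2) .$$

Nonpositive curvature implies that $|a-b| \le \dist(f_1,f_2)$ outside $W_1 \cup W_2 \cup W_3$. So
\begin{align*}
\|a-b\|^2 &\le \energy_3 + \int_{W_1}|a|^2 + \int_{W_2}|b|^2 + 2\int_{W_3}\bigl(|a|^2 + |b|^2\bigr) \\
&\le \energy_3 + 3\eta\,(\energy_1 + \energy_2) .
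\end{align*}
(For example, $\int_{W_1}|a|^2 = \int |a|^2\,P_{H_2}\one_{W_1} \le \eta\,\energy_2$.) Since $1 - \epsilon - 3\eta \ge 3/5$, these estimates combine to give
$$ \tfrac35(\energy_1 + \energy_2) \le \energy_3 + \delta^2/8 .$$
By adding the corresponding inequalities at $f_1$ and~$f_2$, we obtain $\energy \le 2\delta^2$.

Now equip~$Y$ with the invariant measure that comes from~$\mu$ and the Riemannian volume on the fibers. Let $v_l \in L^2(Y)$ be the indicator function of the unit balls around~$f_l$, divided by the square root of the volume of a unit ball. Then $v_l$ is $K_l$-invariant, and $\|v_l\| \le 1$. Since $\mu(W_3) \le 1/10$, we have $\langle v_1,v_2\rangle > 1/2 > \epsilon$ when $\delta$ is small. By~\eqref{TwoAngles}, there is a nonzero $G_n$-invariant function in $L^2(Y)$.

By ergodicity, the square of its absolute value defines an equivariant family of probability measures on the spaces~$Y_x$. Let $r(x)$ be the infimum of the radii of balls that have measure greater than~$1/2$. The centers of all such balls of radius $r(x)+1$ form a nonempty, bounded set. Its circumcenter is a $G_n$-invariant section of~$Y$, as desired.
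\end{proof}

We now prove Theorem~\ref{Small}. Let $p(k) = \mu(E_{G_k})$, so $p(k)$ increases with~$k$, and $p(n) = 1$. The disjoint sets $E_{G_k}$ and $X \smallsetminus E_{G_{k+s}}$ are invariant under $G_{[n] \smallsetminus [k]}$ and~$G_{k+s}$, respectively. Applying Theorem~\ref{Angle} to their indicator functions yields
\begin{equation} \label{Threshold}
p(k)\,\bigl(1 - p(k+s)\bigr) \le \theta^{2(s-3)} \qquad \text{for } 6 \le s \le n-k .
\end{equation}
On the other hand, for $t \le k \le n$, let $k' = k - \lfloor (k-t)/3 \rfloor$. Partition $[k]$ as in Notation~\ref{Triangle}, with the sets~$A_i$ as equal in size as possible, so each $K_l$ is conjugate to a subgroup of~$G_{k'}$. Applying Proposition~\ref{Patch} to each ergodic component of~$G_k$ in~$E_{G_k}$ yields
\begin{equation} \label{Descent}
3\,p(k') \ge p_*\,p(k) .
\end{equation}

Choose $s \ge 6$ with $\theta^{2(s-3)} \le p_*/12$, and then choose $m \ge t$ so that $k' + s < k$ for all $k > m$. If $k > m$ and $p(k) \ge 1/2$, then \eqref{Descent} gives $p(k') \ge p_*/6$, so \eqref{Threshold} gives $p(k'+s) \ge 1/2$. Hence, the smallest~$k$ with $p(k) \ge 1/2$ is at most~$m$. This is the first assertion of the theorem, and the second follows from~\eqref{Threshold}.

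\begin{rem} \label{Buildings}
To conclude that the action in Theorem~\ref{Isometric} is finite, one would like to know that the representations in Corollary~\ref{Homs} are also bounded over nonarchimedean local fields. Our argument does not give this, because the proof of Proposition~\ref{Patch} applies~\eqref{TwoAngles} to vector fields along a section. If $Y_x$ is replaced by a building, then its tangent cones are no longer vector spaces. For the full group $\Aut(F_n)$, the subgroup $\Alt(n)$ allowed us to avoid this issue.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BassLubotzky}
H.~Bass and A.~Lubotzky,
Linear-central filtrations on groups,
in \emph{The Mathematical Legacy of Wilhelm Magnus},
Contemp. Math. \textbf{169} (Amer. Math. Soc., 1994), pp.~45--98.

\bibitem{BV-problems}
M.~R.~Bridson and K.~Vogtmann,
Automorphism groups of free groups, surface groups and free abelian groups,
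in \emph{Problems on Mapping Class Groups and Related Topics}, ed. B.~Farb,
(Amer. Math. Soc., 2006), pp.~301--316.

\bibitem{BV-spheres}
M.~R.~Bridson and K.~Vogtmann,
Actions of automorphism groups of free groups on homology spheres and acyclic manifolds,
\emph{Comment. Math. Helv.} \textbf{86} (2011) 73--90.

\bibitem{BridsonWade}
M.~R.~Bridson and R.~D.~Wade,
Actions of higher-rank lattices on free groups,
\emph{Compos. Math.} \textbf{147} (2011) 1573--1580.

\bibitem{BFH}
A.~Brown, D.~Fisher, and S.~Hurtado,
Zimmer's conjecture for actions of $\SL(m,\integer)$,
\emph{Invent. Math.} \textbf{221} (2020) 1001--1060.

\bibitem{CCL}
E.~A.~Carlen, M.~C.~Carvalho, and M.~Loss,
Determination of the spectral gap for Kac's master equation and related stochastic evolution,
\emph{Acta Math.} \textbf{191} (2003) 1--54.

\bibitem{Ekeland}
I.~Ekeland,
On the variational principle,
\emph{J. Math. Anal. Appl.} \textbf{47} (1974) 324--353.

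\bibitem{EvraKaufman}
S.~Evra and T.~Kaufman,
Bounded degree cosystolic expanders of every dimension,
in \emph{Proc. 48th ACM Symposium on Theory of Computing}, (ACM, 2016), pp.~36--48.

\bibitem{FormanekProcesi}
E.~Formanek and C.~Procesi,
The automorphism group of a free group is not linear,
\emph{J. Algebra} \textbf{149} (1992) 494--499.

\bibitem{Furman}
A.~Furman,
On Popa's cocycle superrigidity theorem,
\emph{Int. Math. Res. Not.} (2007), Art.~ID rnm073.

\bibitem{GrunewaldLubotzky}
F.~Grunewald and A.~Lubotzky,
Linear representations of the automorphism group of a free group,
\emph{Geom. Funct. Anal.} \textbf{18} (2009) 1564--1608.

\bibitem{KKN}
M.~Kaluba, D.~Kielak, and P.~W.~Nowak,
On property~(T) for $\Aut(F_n)$ and $\SL_n(\integer)$,
\emph{Ann. of Math.} \textbf{193} (2021) 539--562.

\bibitem{Kassabov}
M.~Kassabov,
Kazhdan constants for $\SL_n(\integer)$,
\emph{Internat. J. Algebra Comput.} \textbf{15} (2005) 971--995.

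\bibitem{KleidmanLiebeck}
P.~Kleidman and M.~Liebeck,
\emph{The Subgroup Structure of the Finite Classical Groups,}
(Cambridge, 1990).

\bibitem{Ledrappier}
F.~Ledrappier,
Positivity of the exponent for stationary sequences of matrices,
in \emph{Lyapunov Exponents}, Lecture Notes in Math. \textbf{1186} (Springer, 1986), pp.~56--73.

\bibitem{LeeMiller}
H.~Lee and N.~Miller,
Groups with Property~(T) and the Zimmer program,
preprint (2026), arXiv:2612.17293.

\bibitem{MorrisZimmer}
D.~W.~Morris and R.~J.~Zimmer,
Volume-preserving actions of simple algebraic $\rational$-groups on low-dimensional manifolds,
\emph{J. Topol. Anal.} \textbf{4} (2012) 115--120.

\bibitem{PotapchikRapinchuk}
A.~Potapchik and A.~Rapinchuk,
Low-dimensional linear representations of $\Aut F_n$, $n \ge 3$,
\emph{Trans. Amer. Math. Soc.} \textbf{352} (2000) 1437--1451.

\bibitem{Wang}
M.-T.~Wang,
A fixed point theorem of discrete group actions on Riemannian manifolds,
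\emph{J. Differential Geom.} \textbf{50} (1998) 249--267.

\bibitem{Ye-Euler}
S.~Ye,
Euler characteristics and actions of automorphism groups of free groups,
\emph{Algebr. Geom. Topol.} \textbf{18} (2018) 1195--1204.

\bibitem{Ye-survey}
S.~Ye,
A survey of topological Zimmer's program,
preprint (2020), arXiv:2002.01206.

\bibitem{ZimmerBook}
R.~J.~Zimmer,
\emph{Ergodic Theory and Semisimple Groups,}
(Birkh\"auser, 1984).

\end{thebibliography}
\end{document}
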